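\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{defprop}[lemma]{Definition-Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{fact}[remark]{Fact}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bp}{\boxplus_\gamma}
\newcommand{\bt}{\boxtimes_\gamma}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{On the positivity of high temperature convolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent{\bf Abstract.}
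The $\gamma$-convolution of Benaych-Georges, Cuenca and Gorin, and of Mergny and Potters, interpolates between classical and free convolution. It is defined on moment sequences, and whether it maps probability measures to probability measures was left open. We prove that it does, for every $\gamma>0$. We also prove positivity for the quantized $\gamma$-convolution of Cuenca and Do{\l}\k{e}ga, which describes products of Jack polynomials at high temperature. Both statements are predicted by Stanley's conjecture on Jack Littlewood--Richardson coefficients, and our proofs do not assume it.

As further results, we obtain subordination functions, an extension of the $\gamma$-convolution to all probability measures, and positivity of its multiplicative analogue.

\medskip
\noindent{\bf R\'esum\'e.}
La $\gamma$-convolution relie les convolutions classique et libre. Nous montrons qu'elle pr\'eserve la positivit\'e pour tout $\gamma>0$, de m\^eme que ses versions quantifi\'ee et multiplicative, sans supposer la conjecture de Stanley. Nous construisons aussi des fonctions de subordination et \'etendons la $\gamma$-convolution \`a toutes les mesures de probabilit\'e.
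\end{abstract}

\section{Introduction}

\subsection{Positivity of convolutions}

Stanley \cite{Stanley} conjectured in 1989 a positivity property for the coefficients in a product of two Jack polynomials; see \cite{Mickler} for recent work. Write $\theta=1/\alpha$ for the Jack parameter. The conjecture would turn the product of two Jack polynomials in $N$ variables into a random Young diagram. By a scaling limit, it would also define the spectrum of a sum of two independent invariant $N\times N$ matrices at any inverse temperature $\beta=2\theta$ \cite{GM}. For $\theta=1/2,1,2$ this spectrum exists, because the matrices do.

Benaych-Georges, Cuenca and Gorin \cite{BCG} and Mergny and Potters \cite{MP} studied the high temperature regime
\[ N\to\infty,\qquad \theta\to0,\qquad N\theta\to\gamma\in(0,\infty). \]
They found that the limit of the addition is a new operation $\bp$ on moment sequences. It tends to classical convolution as $\gamma\to0$ and to free convolution as $\gamma\to\infty$. Since $\theta\to0$, none of the three matrix models is available, and both papers leave open whether the output is a probability measure. Our first theorem answers this question.

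\begin{theorem}\label{ThmAdd}
Let $\gamma>0$ and let $\mu,\nu$ be probability measures on $\RR$ with finite moments of all orders. Then $\mu\bp\nu$ is the moment sequence of a probability measure. If $\mu$ and $\nu$ are supported in compact intervals $I$ and $J$, this measure is unique and is supported in $I+J$.
\end{theorem}

Cuenca and Do{\l}\k{e}ga \cite{CD} studied the product of Jack polynomials itself in the same regime. Its limit is the \emph{quantized $\gamma$-convolution}, a deformation of the quantized free convolution of Bufetov and Gorin \cite{BG}. It acts on limit shapes of Young diagrams, which here have columns of width one and real heights in $[0,\gamma]$. To our knowledge, its positivity was known only as a consequence of the conjectural positivity at finite $N$.

\begin{theorem}\label{ThmQuant}
For every $\gamma>0$, the quantized $\gamma$-convolution of the measures of two such diagrams is the measure of a third one. In particular, it is a probability measure with density at most $1/\gamma$.
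\end{theorem}

These theorems are proved in Sections~\ref{SubsectAdd} and~\ref{SubsectQuantProof}. We do not prove Stanley's conjecture or the positivity of $\beta$-addition at finite $N$.

\subsection{Dual approach}

Our setting resembles that of Do{\l}\k{e}ga and F\'eray \cite{DF}, which builds on work of Lassalle \cite{Lassalle}. They regard a Jack character as a function of the diagram and expand it in the moments of an anisotropic diagram. They then control the dependence on the Jack parameter through a triangular system whose diagonal does not involve that parameter.

We work with normalized Jack polynomials with one free variable. The system is again triangular, and now $N$ and $\theta$ enter only through the product $\gamma=N\theta$. So the characters make sense when each eigenvalue carries a Jack parameter of its own, or when the columns of a diagram have real heights. In this larger space we can move one eigenvalue at a time, as one adds a box in \cite{Lassalle,DF}. The resulting differential equations obey a maximum principle (Theorem~\ref{ThMain}), and positivity follows.

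The closest earlier results belong to geometric function theory. Ruscheweyh \cite{Rus} and Suffridge \cite{Suf} extended the solution of the P\'olya--Schoenberg conjecture \cite{RS} by showing that prestarlike functions are closed under Hadamard products. In our language, this is positivity of the multiplicative $\gamma$-convolution on the unit circle. Theorem~\ref{ThMain} is a several-variable form of Ruscheweyh's convolution theorem, for which we give a different, self-contained proof. Theorem~\ref{ThmQuant} uses Suffridge's theorem on polynomials as an input. We have not seen either result connected with high temperature convolutions before.

\subsection{Applications}

The maximum principle gives more than positivity. It produces subordination functions, analogous to those of free probability \cite{Biane}. It shows that $\bp$ is a contraction for the L\'evy metric, so that $\bp$ extends to all probability measures, as free convolution does \cite{BV}. It also proves positivity of the multiplicative $\gamma$-convolution on the real line.

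On the discrete side, we obtain a real-rootedness theorem for Jack Littlewood--Richardson coefficients that holds for every $N$ and every $\theta>0$.

\medskip
{\em Outline of the paper.}
Section~\ref{SectDef} defines the characters and the convolutions. Section~\ref{SectPos} proves the maximum principle and treats measures on the line. Section~\ref{SectYD} deals with Young diagrams.

\section{Jack characters and convolutions}\label{SectDef}

\subsection{Measures and moments}

We fix $\gamma>0$; it is unrelated to the parameter of the same name in \cite{DF}. We write
\[ (\gamma)_r=\gamma(\gamma+1)\cdots(\gamma+r-1),\qquad u^{\underline r}=u(u-1)\cdots(u-r+1). \]
The open upper half-plane is $\HH$, and powers of its elements are principal. The $k$-th moment of a measure $\mu$ is $M_k(\mu)$, and its Cauchy transform is $\int (z-x)^{-1}d\mu(x)$. We use the following form of Nevanlinna's theorem.

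\begin{fact}\label{FactNev}
Let $u$ be holomorphic on $\HH$ with $\Im u\le0$. Suppose that $u(z)=z^{-1}+\sum_{k\ge1}m_kz^{-k-1}$ for large $|z|$, with real $m_k$. Then $u$ is the Cauchy transform of a compactly supported probability measure with moments $m_k$. This measure gives no mass to an open interval across which $u$ extends holomorphically with real values.
\end{fact}

\subsection{One-row characters}

Let $P_\lambda$ be the Jack polynomials in $N$ variables with parameter $\theta$ \cite[VI.10]{Mac}. The one-row polynomials are proportional to the coefficients of $\prod_i(1-wa_i)^{-\theta}$. Hence the normalized values
\[ C_r=P_{(r)}(a_1,\dots,a_N)/P_{(r)}(1,\dots,1) \]
satisfy
\begin{equation}\label{EqTriangular}
\exp\Big(\gamma\sum_{k\ge1}\frac{M_k}{k}\,w^k\Big)=\sum_{r\ge0}\frac{(\gamma)_r}{r!}\,C_r\,w^r,
\end{equation}
where $\gamma=N\theta$ and $M_k=\frac1N\sum_ia_i^k$. We take this identity as the definition in general.

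\begin{defprop}\label{PropTriangular}
Equation \eqref{EqTriangular} defines $C_r$ as a polynomial in $M_1,\dots,M_r$, and $M_r$ as a polynomial in $C_1,\dots,C_r$. The coefficients depend only on $\gamma$. We call $C_r(\mu)$ the \emph{characters} of a measure, or of a moment sequence, $\mu$.
\end{defprop}

\begin{proof}
Extracting the coefficient of $w^r$ gives
\[ C_r=\frac{(r-1)!}{(\gamma+1)_{r-1}}\,M_r+(\text{a polynomial in }M_1,\dots,M_{r-1}). \]
This system is triangular with nonzero diagonal.
\end{proof}

The sequences $\mu\bp\nu$ and $\mu\bt\nu$ are defined by
\begin{equation}\label{EqDefConv}
C_r(\mu\bp\nu)=\sum_{k=0}^r\binom rk C_k(\mu)\,C_{r-k}(\nu),\qquad
C_r(\mu\bt\nu)=C_r(\mu)\,C_r(\nu).
\end{equation}
The first is the convolution of \cite{BCG,MP}. It adds the $\gamma$-cumulants, which are, up to normalization, the coefficients of $\log\sum_rC_rx^r/r!$. For centered measures, the second and third moments add, and
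\[ M_4(\mu\bp\nu)=M_4(\mu)+M_4(\nu)+\frac{4\gamma+6}{\gamma+1}\,M_2(\mu)M_2(\nu). \]
The last coefficient passes from the classical value $6$ to the free value $4$.

\subsection{Weighted configurations}

A \emph{weighted configuration} consists of points $a_1,\dots,a_N$, not necessarily distinct, and weights $\theta_1,\dots,\theta_N>0$ with sum $\gamma$. It represents the measure $\mu=\frac1\gamma\sum_i\theta_i\delta_{a_i}$. Every finitely supported probability measure has this form.

Let $(t_1,\dots,t_N)$ have the Dirichlet distribution with parameters $\theta_i$, and put $X=\sum_it_ia_i$. The formula $\EE\prod_i t_i^{k_i}=\prod_i(\theta_i)_{k_i}/(\gamma)_{k_1+\dots+k_N}$ gives the classical identity
\begin{equation}\label{EqDirichlet}
\EE\,(1-wX)^{-\gamma}=\prod_i(1-wa_i)^{-\theta_i}
\end{equation}
for small $w$; see \cite{Carlson,Kerov}. Therefore $C_r(\mu)=\EE X^r$. For real points, analytic continuation gives
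\[ \EE(z-X)^{-\gamma}=\prod_i(z-a_i)^{-\theta_i}\qquad(z\in\HH). \]

If $g$ is holomorphic on a convex open set $D\subset\CC$, its \emph{Dirichlet average}
\[ G(a_1,\dots,a_N)=\EE\,g(X) \]
is holomorphic on $D^N$. We write $\partial_i=\partial/\partial a_i$. The equations below are the Euler--Poisson equations of \cite{Carlson}.

\begin{lemma}\label{LemEPD}
Let $D$ be an open disc. For $x\in D$ we have $G(x,\dots,x)=g(x)$ and $\partial_iG(x,\dots,x)=\theta_ig'(x)/\gamma$. For $i\ne j$,
\begin{equation}\label{EqEPD}
(a_i-a_j)\,\partial_i\partial_jG=\theta_j\,\partial_iG-\theta_i\,\partial_jG .
\end{equation}
\end{lemma}

\begin{proof}
The first two claims follow from $\sum_i t_i=1$ and $\EE t_i=\theta_i/\gamma$. The right-hand side of \eqref{EqDirichlet} satisfies \eqref{EqEPD}, because $u_i=w/(1-wa_i)$ obeys $u_i-u_j=(a_i-a_j)u_iu_j$. Expanding in $w$ proves \eqref{EqEPD} for every polynomial $g$. A holomorphic function on a disc is a locally uniform limit of polynomials.
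\end{proof}

\section{Positivity}\label{SectPos}

\subsection{Main result}

Let $D$ be an open disc or an open half-plane. For $x\in D$, put
\[ K_D(x)=\Big\{\frac1{\zeta-x}:\ \zeta\in\CC\setminus D\Big\}\cup\{0\}. \]
This is a closed disc, and in particular it is convex.

\begin{theorem}\label{ThMain}
Let $g$ be holomorphic and without zeros on $D$, and suppose that
\[ \frac{g'(x)}{\gamma\,g(x)}\in K_D(x)\qquad(x\in D). \]
Then, for any positive weights with sum $\gamma$, the Dirichlet average $G$ has no zeros on $D^N$, and
\[ u_i:=\frac{\partial_iG}{\theta_i\,G}\in K_D(a_i)\qquad(a\in D^N,\ 1\le i\le N). \]
\end{theorem}

By convexity of $K_D(x)$, the hypothesis holds whenever $g'/g=\sum_j\theta'_j/(\zeta_j-x)$, with positive $\theta_j'$ of sum $\gamma$ and points $\zeta_j\notin D$. The value $\zeta_j=\infty$ is allowed.

\begin{proof}
A half-plane $D$ is an increasing union of discs $D'$, and $K_D(x)$ is the intersection of the corresponding $K_{D'}(x)$. So it suffices to treat discs. After an affine change of variable, $D$ is the unit disc and
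\[ K_D(x)=\Big\{\frac{w}{1-xw}:\ |w|\le1\Big\}. \]
Let $\Delta_r$ be the closed polydisc of radius $r$. Call $r\in[0,1)$ \emph{good} if the conclusion holds on $\Delta_r$. By Lemma~\ref{LemEPD}, the conclusion holds at every diagonal point $(x,\dots,x)$, so $0$ is good. We show that the interval of good radii is closed and open in $[0,1)$.

\emph{Closedness.} Suppose that $0<R<1$ and that every $r<R$ is good. Then $|u_i|\le1/(1-R)$ in the interior of $\Delta_R$. Integrating $d\log G$ along rays gives
\[ |G(a)|\ge|G(0)|\,e^{-\gamma R/(1-R)} \]
there. So $G$ has no zeros on $\Delta_R$, and $R$ is good by continuity.

\emph{Openness.} Let $R$ be good. On $\Delta_R$ we can write
\[ u_i=\frac{w_i}{1-a_iw_i},\qquad w_i=\frac{u_i}{1+a_iu_i},\qquad |w_i|\le1. \]
For $r>R$ close enough to $R$, the function $G$ has no zeros on $\Delta_r$, the $w_i$ are holomorphic near $\Delta_r$, and
\[ M:=\max_i\max_{\Delta_r}|w_i|<1/r . \]
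We must show that $M\le1$. Suppose that $M>1$.

Among the pairs $(i,a)$ with $a\in\Delta_r$ and $|w_i(a)|=M$, choose one with as many coordinates equal to $a_i$ as possible. Since $|w_i|\le1$ on the diagonal, there is an index $j$ with $a_j\ne a_i$.

Consider $w_i$ as a function of its $j$-th variable alone. It is not constant, since otherwise we could replace $a_j$ by $a_i$. Its modulus on the closed disc of radius $r$ is largest at $a_j$. The maximum principle gives $|a_j|=r$, and the boundary Schwarz lemma gives
\begin{equation}\label{EqKappa}
\kappa:=\frac{a_j\,\partial_jw_i}{w_i}\in(0,\infty).
\end{equation}

On the other hand, dividing \eqref{EqEPD} by $\theta_iG$ gives
\[ (a_i-a_j)\,\partial_ju_i=\theta_j\big(u_i-u_j-(a_i-a_j)u_iu_j\big)
=\frac{\theta_j\,(w_i-w_j)}{(1-a_iw_i)(1-a_jw_j)}. \]
Also $\partial_ju_i=\partial_jw_i/(1-a_iw_i)^2$. Put
\[ \sigma=a_i/a_j,\qquad \rho=w_j/w_i,\qquad v=a_jw_i . \]
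Then $|\sigma|\le1$, $\sigma\ne1$, $|\rho|\le1$ and $|v|=rM<1$. The last two formulas for $\partial_ju_i$ yield
\[ \kappa=-\theta_j\,\frac{(1-\sigma v)(1-\rho)}{(1-\sigma)(1-\rho v)} . \]
In particular $\rho\neq1$. Using $\frac{1-sv}{(1-s)(1-v)}=\frac1{1-s}+\frac v{1-v}$ for $s=\rho$ and $s=\sigma$, we rewrite this as
\begin{equation}\label{EqContra}
\kappa\Big(\frac1{1-\rho}+\frac v{1-v}\Big)+\theta_j\Big(\frac1{1-\sigma}+\frac v{1-v}\Big)=0 .
\end{equation}
Now $\Re\frac1{1-s}\ge\frac12$ for $|s|\le1$, $s\ne1$, and $\Re\frac v{1-v}>-\frac12$ for $|v|<1$. Both brackets in \eqref{EqContra} therefore have positive real part. This contradicts \eqref{EqKappa}.
\end{proof}

\subsection{Additive convolution}\label{SubsectAdd}

We start with finitely supported measures, for which we obtain one subordination function for each atom.

\begin{proposition}\label{PropSub}
Let $\mu$ and $\nu$ be represented by real weighted configurations $(a_i,\theta_i)$ and $(b_j,\theta'_j)$. There are probability measures $k_1,\dots,k_N$, supported in
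\[ [\min a+\min b,\ \max a+\max b], \]
such that $\sum_i\frac{\theta_i}{\gamma}k_i$ has the moments $\mu\bp\nu$. The Cauchy transform of $k_i$ has the form
\[ \frac1{\omega_i(z)-a_i},\qquad\text{with }\ \Im\omega_i(z)\ge\Im z\quad(z\in\HH). \]
\end{proposition}

\begin{proof}
Let $X$ and $X'$ be the Dirichlet means of the two configurations, taken independent. Put
\[ F(z)=\EE\,(z-X-X')^{-\gamma}\qquad(z\in\HH). \]
By \eqref{EqDefConv}, $\EE(X+X')^r=C_r(\mu\bp\nu)$. So \eqref{EqTriangular} gives, for large $|z|$,
\begin{equation}\label{EqMoments}
-\frac{F'(z)}{\gamma F(z)}=\sum_{k\ge0}\frac{M_k(\mu\bp\nu)}{z^{k+1}} .
\end{equation}

Fix $z\in\HH$ and let $D=\{x:\Im x<\Im z\}$. The function
\[ g(x)=\EE\,(z-x-X')^{-\gamma}=\prod_j(z-b_j-x)^{-\theta'_j} \]
satisfies the hypothesis of Theorem~\ref{ThMain} on $D$, and its Dirichlet average at $a$ is $F(z)$. Hence $F(z)\neq0$, and
\[ u_i(z)=\frac{\gamma\,\EE\big[t_i\,(z-X-X')^{-\gamma-1}\big]}{\theta_i\,F(z)}\in K_D(a_i). \]
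In particular $\Im u_i\le0$.

This formula shows that $u_i$ is holomorphic on $\HH$ and equals $z^{-1}+O(z^{-2})$ at infinity. It also shows that $u_i$ extends with real values across the complement of the stated interval. By Fact~\ref{FactNev}, $u_i$ is the Cauchy transform of a probability measure $k_i$ on that interval. It does not vanish on $\HH$, so membership in $K_D(a_i)$ is exactly the assertion about $\omega_i$.

Finally, $\sum_it_i=1$ gives $-F'/(\gamma F)=\sum_i\frac{\theta_i}\gamma u_i$. Comparing with \eqref{EqMoments} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmAdd}]
Choose finitely supported $\mu_n\to\mu$ and $\nu_n\to\nu$, converging weakly and in all moments. In the compact case, choose them inside $I$ and $J$. By Proposition~\ref{PropSub}, each $\mu_n\bp\nu_n$ is a probability measure. By Definition-Proposition~\ref{PropTriangular}, its moments converge to the sequence $\mu\bp\nu$.

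Bounded even moments give tightness and uniform integrability of every power. So any weak limit point has the required moments. In the compact case it is supported in $I+J$, and is therefore determined by its moments.
\end{proof}

\begin{remark}
Take $\gamma=2$ and $\mu=\nu=\frac12(\delta_{-1}+\delta_1)$. Then $X$ and $X'$ are uniform on $[-1,1]$, and $F(z)=\frac14\log\frac{z^2}{z^2-4}$. The measure $\mu\boxplus_2\mu$ has density
\[ \frac{4}{|x|\,(4-x^2)\big(\pi^2+\log^2\frac{x^2}{4-x^2}\big)}\qquad(0<|x|<2). \]
\end{remark}

\subsection{Arbitrary probability measures}

\begin{lemma}\label{LemLevy}
Let $\mu,\tilde\mu,\nu$ be finitely supported probability measures on $\RR$, and let $\eta,\varepsilon\ge0$. If
\[ \tilde\mu\big((x+\eta,\infty)\big)\le\mu\big((x,\infty)\big)+\varepsilon\qquad\text{for all }x, \]
then the same inequalities hold for $\tilde\mu\bp\nu$ and $\mu\bp\nu$.
\end{lemma}

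\begin{proof}
The convolution commutes with translations, so we may take $\eta=0$. We may also assume $\varepsilon<1$.

The quantile functions satisfy $\tilde Q(p)\le Q(p+\varepsilon)$ for $0<p\le1-\varepsilon$. Pair $\tilde Q(p)$ with $Q(p+\varepsilon \bmod 1)$. This represents $\mu$ and $\tilde\mu$ by configurations $a$ and $\tilde a$ with the same weights. Moreover $\tilde a_i\le a_i$, except on a set of indices of total weight at most $\gamma\varepsilon$.

Fix $z\in\HH$ and keep the notation of Proposition~\ref{PropSub}. Integrating \eqref{EqMoments} gives
\[ F(z)=\exp\Big(-\gamma\int\log(z-c)\,d(\mu\bp\nu)(c)\Big). \]
The quantity
\[ A(a)=\frac1\pi\int\arg(z-c)\,d(\mu\bp\nu)(c) \]
is continuous in $a\in\RR^N$, so $-\pi\gamma A$ is a continuous argument of $F(z)$. Therefore
\[ \partial_iA=-\frac{\theta_i}{\pi\gamma}\,\Im u_i\ge0 . \]

Now let the $i$-th point $\xi$ vary over $D=\{\Im\xi<\Im z\}$, with the other points fixed. By Theorem~\ref{ThMain}, $-\Im u_i$ is a nonnegative harmonic function of $\xi$, bounded by $1/(\Im z-\Im\xi)$. Its Poisson representation thus has no linear term, and its integral over any horizontal line in $D$ is at most $\pi$.

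Consequently, moving one point to the left does not increase $A$, and moving it to the right increases $A$ by at most $\theta_i/\gamma$. Moving the points one at a time gives $A(\tilde a)\le A(a)+\varepsilon$. Let $z$ tend to a real $x$ that is an atom of neither convolution. This gives the claimed inequality at $x$, and right-continuity gives it everywhere.
\end{proof}

\begin{theorem}\label{ThmExtension}
The operation $\bp$ extends uniquely from finitely supported measures to a weakly continuous operation on all probability measures on $\RR$. The extension is commutative and associative. It has the moments prescribed by \eqref{EqDefConv} when both factors have all moments finite. For the L\'evy metric $d$, it satisfies
\[ d(\mu\bp\nu,\ \tilde\mu\bp\tilde\nu)\le d(\mu,\tilde\mu)+d(\nu,\tilde\nu). \]
\end{theorem}

\begin{proof}
For finitely supported measures, the inequality follows from Lemma~\ref{LemLevy} with $\eta=\varepsilon$, from commutativity and from the triangle inequality. These measures are dense for $d$, which is complete and metrizes weak convergence. This gives the extension and the inequality.

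The proof of Theorem~\ref{ThmAdd} identifies the moments. Commutativity and associativity hold for compactly supported measures by \eqref{EqDefConv}, and pass to limits.
\end{proof}

\subsection{Multiplicative convolution}

\begin{theorem}\label{ThmMult}
Let $\mu$ and $\nu$ be probability measures with finite moments of all orders, with $\mu$ on $[0,\infty)$ and $\nu$ on $\RR$. Then $\mu\bt\nu$ is the moment sequence of a probability measure.
\end{theorem}

\begin{proof}
By the approximation used for Theorem~\ref{ThmAdd}, we may assume that both measures are finitely supported and that all $a_i>0$. Put $F(z)=\EE(z-XX')^{-\gamma}$. As in \eqref{EqMoments}, the expansion of $-F'/(\gamma F)$ at infinity has the coefficients $M_k(\mu\bt\nu)$.

Fix $z\in\HH$. The half-plane $D=\{x:\Im(z\bar x)>0\}$ contains $(0,\infty)$ and none of the points $z/b_j$. So Theorem~\ref{ThMain} applies to
\[ g(x)=\prod_j(z-xb_j)^{-\theta'_j}, \]
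with the branch that is principal for $x>0$. The Dirichlet average of $g$ at $a$ is $F(z)$, which is therefore nonzero. Since $F$ is homogeneous of degree $-\gamma$ in $(z,a)$,
\[ -\frac{F'(z)}{\gamma F(z)}=\sum_i\frac{\theta_i}\gamma\cdot\frac{1+a_iu_i}{z}. \]

Write $u_i=1/(\zeta_i-a_i)$, with $\zeta_i\notin D$ or $\zeta_i=\infty$. If $\zeta_i=0$, the $i$-th term vanishes. Otherwise $\Im(z/\zeta_i)\le0$, and
\[ \frac{1+a_iu_i}z=\frac1{z-a_i\,z/\zeta_i} \]
has negative imaginary part. Fact~\ref{FactNev} concludes the proof.
\end{proof}

\section{Application: large Young diagrams}\label{SectYD}

\subsection{Generalized Young diagrams}

A \emph{diagram of height $\gamma$} is a list of real column heights
\[ y=(y_1,\dots,y_n),\qquad\gamma\ge y_1\ge\dots\ge y_n\ge0 . \]
Columns of height zero may be appended freely. A partition $\lambda$ with at most $N$ rows gives the diagram $y=\theta\lambda'$ of height $\gamma=N\theta$, where $\lambda'$ is the conjugate partition. This is an anisotropic diagram as in \cite{DF}. When the number of columns stays bounded, the high temperature limits of such diagrams are exactly the diagrams of height $\gamma$.

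The row of $y$ at height $s$ has length $\ell(s)=\#\{j:y_j>s\}$. Let $\mu_y$ be the image of the uniform probability measure on $[0,\gamma]$ under $s\mapsto\ell(s)-s$. It has density $1/\gamma$ on a finite union of intervals, and it is the limit of the empirical measures of the particles $\lambda_i-\theta(i-1)$. Put
\[ H_y(u)=\prod_{j=1}^n\frac{u-j+1+y_j}{u-j+1}. \]
We write $[k]$ for the diagram with $k$ columns of height $\gamma$, so that $H_{[k]}(u)=(u+\gamma)^{\underline k}/u^{\underline k}$.

\begin{defprop}\label{PropPhi}
There are unique numbers $p_0,\dots,p_n$ such that $H_y=\sum_kp_kH_{[k]}$. The polynomial $\phi_y(x)=\sum_kp_kx^k$ is the \emph{character} of $y$. Its Taylor coefficients at $x=1$ and the moments of $\mu_y$ determine each other by triangular polynomial relations that depend only on $\gamma$.
\end{defprop}

\begin{proof}
The rational functions that are bounded at infinity and have at most simple poles, all in $\{0,\dots,n-1\}$, form a space of dimension $n+1$. The functions $H_{[0]},\dots,H_{[n]}$ are a basis of it, since for $k\geq1$ the largest pole of $H_{[k]}$ is $k-1$. The Chu--Vandermonde identity gives
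\begin{equation}\label{EqHphi}
H_y(u)=\sum_{r\ge0}\frac{(\gamma)_r}{u^{\underline r}}\cdot\frac{\phi_y^{(r)}(1)}{r!}.
\end{equation}
For large $u$ we have $\log H_y(u)=\int_0^\gamma\sum_{j\le\ell(s)}(u-j+1+s)^{-1}ds$. Telescoping yields
\[ \log\frac{H_y(u-1)}{H_y(u)}=\gamma\int\frac{d\mu_y(x)}{u-x}-\log\frac{u+\gamma}u . \]
Expanded in powers of $1/u$, both identities are triangular with nonzero diagonal.
\end{proof}

Okounkov and Olshanski's binomial formula, together with their generating series for one-row shifted Jack polynomials \cite{OO1,OO2}, is identity \eqref{EqHphi} for partitions. In our notation it states that
\begin{equation}\label{EqOO}
\frac{P_\lambda(x,1,\dots,1)}{P_\lambda(1,\dots,1)}=\phi_{\theta\lambda'}(x),\qquad\gamma=N\theta .
\end{equation}
Up to normalization, the Taylor coefficients of $\log\phi_y$ at $1$ are the quantized $\gamma$-cumulants of \cite{CD}. The quantized $\gamma$-convolution adds these cumulants, so it is the moment sequence attached to $\phi_y\phi_{y'}$. Theorem~\ref{ThmQuant} is therefore the following statement.

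\begin{theorem}\label{ThmDiagrams}
Let $y$ and $y'$ be diagrams of height $\gamma$ with $n$ and $n'$ columns. There is a diagram $y''$ of height $\gamma$ with $n+n'$ columns such that $\phi_{y''}=\phi_y\,\phi_{y'}$.
\end{theorem}

\subsection{Proof of positivity}\label{SubsectQuantProof}

For $0<\eta<2\pi/L$, let $\mathcal T_L(\eta)$ be the set of polynomials of degree $L$ whose zeros lie on the unit circle, any two of them separated by an angle at least $\eta$. We use the following theorem; see also \cite{Lam}.

\begin{theorem}[Suffridge \cite{Suf}]\label{ThmSuf}
Write $\prod_{j=1}^L\big(1+e^{\mathrm i(2j-L-1)\eta/2}w\big)=\sum_rc_rw^r$. If $\sum_rc_ra_rw^r$ and $\sum_rc_rb_rw^r$ belong to $\mathcal T_L(\eta)$, then so does $\sum_rc_ra_rb_rw^r$.
\end{theorem}

The set $\mathcal T_L(\eta)$ is invariant under rotations of $w$. So the theorem also holds when the $c_r$ are the coefficients of $\prod_{j=1}^L(1-e^{\mathrm i(j-1)\eta}w)$, and we use this form.

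The idea is to wrap the diagrams around a circle of length $L+\gamma$. On that circle the parameter $\gamma$ is congruent to the negative integer $-L$, which brings us to the polynomial case.

\begin{proof}[Proof of Theorem~\ref{ThmDiagrams}]
Put $m=n+n'$ and take an integer $L>m$. Set $\eta=2\pi/(L+\gamma)$ and $q^s=e^{\mathrm i\eta s}$, so that $q^{L}=q^{-\gamma}$. Pad every diagram with empty columns up to $L$ columns, and define
\[ A_y(w)=\prod_{j=1}^L\big(1-w\,q^{\,j-1-y_j}\big). \]
The exponents $j-1-y_j$ lie in $[-\gamma,L-1]$ and increase by at least one at each step. The gap from the last to the first, modulo $L+\gamma$, is also at least one. Thus $A_y\in\mathcal T_L(\eta)$.

Write $A_{[0]}(w)=\sum_rc_rw^r$. The relation $q^L=q^{-\gamma}$ gives
\begin{equation}\label{EqRotation}
A_{[k]}(w)=A_{[0]}(q^kw)\qquad(0\le k\le L).
\end{equation}

\emph{Step 1: expansion.} The polynomials $A_y$ and $A_{[0]},\dots,A_{[n]}$ are all divisible by $\prod_{j=n+1}^L(1-wq^{j-1})$. The quotient of $A_{[k]}$ is
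\[ B_k(w)=\prod_{j=1}^k(1-wq^{j-1-\gamma})\prod_{j=k+1}^n(1-wq^{j-1}). \]
For $1\le l\le n$, the value $B_k(q^{1-l})$ vanishes when $k<l$ and is nonzero when $k=l$. Hence $B_0,\dots,B_n$ form a basis of the polynomials of degree at most $n$. We obtain a unique expansion
\[ A_y=\sum_{k=0}^np_k^LA_{[k]},\qquad\phi^L_y(x):=\sum_kp_k^Lx^k . \]
Setting $w=0$ gives $\phi_y^L(1)=1$. By \eqref{EqRotation},
\[ A_y(w)=\sum_rc_r\,\phi_y^L(q^r)\,w^r. \]
The same holds for $y'$.

\emph{Step 2: convolution.} Write $\phi_y^L\phi_{y'}^L=\sum_{k=0}^m\pi_k^Lx^k$. By Theorem~\ref{ThmSuf} and \eqref{EqRotation}, the polynomial
\[ A(w):=\sum_rc_r\,\phi_y^L(q^r)\,\phi_{y'}^L(q^r)\,w^r=\sum_{k=0}^m\pi^L_kA_{[k]}(w) \]
belongs to $\mathcal T_L(\eta)$. It satisfies $A(0)=1$.

Every $A_{[k]}$ with $k\le m$ vanishes at $q^{-e}$ for $e=m,\dots,L-1$, and so does $A$. The other $m$ zeros of $A$ must keep an angular distance at least $\eta$ from these and from one another. They can therefore be written $q^{-e_1},\dots,q^{-e_m}$ with
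\[ -\gamma\le e_1,\qquad e_{j+1}\ge e_j+1,\qquad e_m\le m-1 . \]
So the numbers $y_j^L=j-1-e_j$ form a diagram $y^L$ of height $\gamma$ with $m$ columns, and $A=A_{y^L}$.

\emph{Step 3: limit.} Fix a real number $u$ that is not an integer, and let $L\to\infty$. Uniformly over diagrams $d$ with at most $m$ columns,
\[ \frac{A_d(q^{-u})}{A_{[0]}(q^{-u})}=\prod_{j=1}^m\frac{1-q^{\,j-1-d_j-u}}{1-q^{\,j-1-u}}\longrightarrow H_d(u). \]
The functions $H_{[0]},\dots,H_{[n]}$ are linearly independent, so we can choose $n+1$ such points $u$ at which their matrix of values is invertible. Evaluating the expansion of Step~1 at these points shows that $p_k^L\to p_k$. The same applies to $y'$. Hence $\pi_k^L$ tends to the coefficient $\pi_k$ of $x^k$ in $\phi_y\phi_{y'}$.

The diagrams of height $\gamma$ with $m$ columns form a compact set. Let $y''$ be a limit point of the $y^L$. The identity $A_{y^L}=\sum_k\pi_k^LA_{[k]}$ becomes $H_{y''}=\sum_k\pi_kH_{[k]}$ in the limit. This says that $\phi_{y''}=\phi_y\phi_{y'}$.
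\end{proof}

\begin{remark}
Suppose that the row lengths $\ell(s)$ are unbounded but have finite moments of all orders. Keep only the first $n$ columns of each diagram and let $n\to\infty$. By Definition-Proposition~\ref{PropPhi} and the argument for Theorem~\ref{ThmAdd}, the quantized convolution is still the moment sequence of a probability measure with density at most $1/\gamma$.
\end{remark}

\subsection{Products of Jack polynomials}

Because the characters depend on $N$ and $\theta$ only through $\gamma$, Theorem~\ref{ThmDiagrams} also says something before any limit is taken. For partitions $\lambda,\kappa$ with at most $N$ rows, define normalized Littlewood--Richardson coefficients by
\[ \frac{P_\lambda}{P_\lambda(1^N)}\cdot\frac{P_\kappa}{P_\kappa(1^N)}=\sum_\rho\hat c^{\,\rho}_{\lambda\kappa}\,\frac{P_\rho}{P_\rho(1^N)} . \]
They sum to one, and Stanley's conjecture predicts that they are nonnegative.

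\begin{corollary}
Let $N\ge1$, $\theta>0$ and $m=\lambda_1+\kappa_1$. The polynomial
\[ \sum_\rho\hat c^{\,\rho}_{\lambda\kappa}\prod_{j=1}^m\big(u-j+1+\theta\rho'_j\big) \]
has $m$ real zeros. They lie in $[-N\theta,\,m-1]$, and any two of them differ by at least one.
\end{corollary}

\begin{proof}
Only partitions with $\rho_1\le m$ occur in the product. Set all variables but one equal to $1$. By \eqref{EqOO} and Theorem~\ref{ThmDiagrams} with $\gamma=N\theta$,
\[ \sum_\rho\hat c^{\,\rho}_{\lambda\kappa}\,\phi_{\theta\rho'}=\phi_{\theta\lambda'}\,\phi_{\theta\kappa'}=\phi_{y''} \]
for some diagram $y''$ with $m$ columns. The passage from $\phi$ to $H$ is linear. So the polynomial equals $u^{\underline m}H_{y''}(u)$, whose zeros are the numbers $j-1-y''_j$.
\end{proof}

Each product in this sum has its zeros in the same interval and with the same spacing. The corollary shows that the weighted average keeps both properties, although the signs of the weights are not known.

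{\small
\begin{thebibliography}{99}

\bibitem{BCG} F.~Benaych-Georges, C.~Cuenca and V.~Gorin. Matrix addition and the Dunkl transform at high temperature. \emph{Comm. Math. Phys.} 394 (2022), 735--795.

\bibitem{BV} H.~Bercovici and D.~Voiculescu. Free convolution of measures with unbounded support. \emph{Indiana Univ. Math. J.} 42 (1993), 733--773.

\bibitem{Biane} P.~Biane. Processes with free increments. \emph{Math. Z.} 227 (1998), 143--174.

\bibitem{BG} A.~Bufetov and V.~Gorin. Representations of classical Lie groups and quantized free convolution. \emph{Geom. Funct. Anal.} 25 (2015), 763--814.

\bibitem{Carlson} B.~C. Carlson. \emph{Special Functions of Applied Mathematics}. Academic Press, 1977.

\bibitem{CD} C.~Cuenca and M.~Do{\l}\k{e}ga. Discrete $N$-particle systems at high temperature through Jack generating functions. Preprint, 2025.

\bibitem{DF} M.~Do{\l}\k{e}ga and V.~F\'eray. On Kerov polynomials for Jack characters. Extended abstract, 2012.

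\bibitem{GM} V.~Gorin and A.~W. Marcus. Crystallization of random matrix orbits. \emph{Int. Math. Res. Not.} (2020), 883--913.

\bibitem{Kerov} S.~Kerov. Interlacing measures. In \emph{Kirillov's Seminar on Representation Theory}, Amer. Math. Soc. Transl. Ser.~2, 181 (1998), 35--83.

\bibitem{Lam} M.~Lamprecht. Suffridge's convolution theorem for polynomials and entire functions having only real zeros. \emph{Adv. Math.} 288 (2016), 426--463.

\bibitem{Lassalle} M.~Lassalle. Jack polynomials and free cumulants. \emph{Adv. Math.} 222 (2009), 2227--2269.

\bibitem{Mac} I.~G. Macdonald. \emph{Symmetric Functions and Hall Polynomials}. Second edition, Oxford University Press, 1995.

\bibitem{MP} P.~Mergny and M.~Potters. Rank one HCIZ at high temperature: interpolating between classical and free convolutions. \emph{SciPost Phys.} 12 (2022), 022.

\bibitem{Mickler} R.~Mickler. Hidden structure of Jack Littlewood--Richardson coefficients. arXiv:2605.10608, 2026.

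\bibitem{OO1} A.~Okounkov and G.~Olshanski. Shifted Jack polynomials, binomial formula, and applications. \emph{Math. Res. Lett.} 4 (1997), 69--78.

\bibitem{OO2} A.~Okounkov and G.~Olshanski. Asymptotics of Jack polynomials as the number of variables goes to infinity. \emph{Int. Math. Res. Not.} (1998), 641--682.

\bibitem{Rus} S.~Ruscheweyh. Linear operators between classes of prestarlike functions. \emph{Comment. Math. Helv.} 52 (1977), 497--509.

\bibitem{RS} S.~Ruscheweyh and T.~Sheil-Small. Hadamard products of schlicht functions and the P\'olya--Schoenberg conjecture. \emph{Comment. Math. Helv.} 48 (1973), 119--135.

\bibitem{Stanley} R.~P. Stanley. Some combinatorial properties of Jack symmetric functions. \emph{Adv. Math.} 77 (1989), 76--115.

\bibitem{Suf} T.~J. Suffridge. Starlike functions as limits of polynomials. In \emph{Advances in Complex Function Theory}, Lecture Notes in Math. 505, Springer, 1976, 164--203.

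\end{thebibliography}
}
\end{document}
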